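\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\vel}{\mathsf{v}}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Schr\"odinger-Poisson system with a doping profile]
{Resolution into localized states for the nonlinear
Schr\"odinger-Poisson system with a doping profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long time behavior of the focusing Schr\"odinger-Poisson system in $\R^3$,
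with no assumption of symmetry, smallness or spatial decay on the data.
Without doping, or when the doping region remains overcharged,
every global solution bounded in $H^1$ splits into a fixed finite number of localized states,
which separate and have asymptotic velocities, and a remainder tending to zero in $L^q$, $2<q<6$.
For $2<p<\frac73$, the boundedness holds for all data of finite energy.
For a general doping profile, the same description is valid outside
every cone $|x|\le\delta t$.
The main tool is a virial functional whose convex weight is selected by a maximization problem,
in the spirit of Graf's construction for the $N$-body problem.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Cauchy problem
\begin{equation}\label{SP}
\begin{cases}
i\psi_t+\Delta\psi-e\phi\psi+|\psi|^{p-1}\psi=0 &\text{in }\R_+\times\R^3,\\
-\Delta\phi=\frac e2\big(|\psi|^2-\rho(x)\big) &\text{in }\R_+\times\R^3,\\
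\psi(0)=\psi_0\in H^1(\R^3),
\end{cases}
\end{equation}
where $e>0$ and $2<p<5$. In semiconductor models, $|\psi|^2$ is the density of the carriers,
and the \emph{doping profile} $\rho$ is the charge density of the fixed impurities.
Our aim is to describe a general solution of \eqref{SP} as $t\to\infty$.

Much of the literature concerns standing waves $e^{i\omega t}u(x)$.
For $\rho\equiv0$, their existence and their stability or instability are studied in
\cite{BJL,BS,CDSS,JL}. Colin and Watanabe \cite{CW1,CW2,CW3} took up these questions
in the presence of a doping profile, and \cite{CW1} is our starting point.
Orbital stability only concerns data close to a standing wave.
The soliton resolution conjecture predicts much more:
a bounded solution should break up into finitely many solitary waves and radiation.
In its weak form, called the petite conjecture in \cite{So},
solitary waves are replaced by solutions that stay localized for all time.

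The closest earlier result is due to Tao \cite{T2}.
For nonlinear Schr\"odinger equations in dimension at least five,
with a mass-supercritical and energy-subcritical nonlinearity,
he proved that a bounded solution is asymptotically a free wave
plus boundedly many translates of elements of a compact set.
In dimension three, the decompositions in \cite{T1,LS,SW} involve a weakly localized part,
which is not shown to be compact, and \cite{T1,LS} assume radial symmetry.
For the Coulomb interaction without the power term,
Lenzmann and Lewin \cite{LL} bounded the time average of the charge that stays near a nucleus.
Recently Xie \cite{X} proved modified scattering for large data of finite variance
in the defocusing case, where no bound state appears.
We are not aware of a resolution theorem for \eqref{SP} which allows solitary waves.

Let us fix the assumptions. The doping profile is real-valued and satisfies
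\begin{equation}\label{rho}
|\rho(x)|\le C(1+|x|)^{-\alpha}\quad\text{for some }\alpha>4,
\qquad Z:=\int_{\R^3}\rho\,dx .
\end{equation}
Its sign and size are arbitrary. Gaussians and characteristic functions of bounded sets are allowed.
The solution $\psi\in C([0,\infty),H^1)$ is assumed to satisfy
\begin{equation}\label{bd}
\sup_{t\ge0}\|\psi(t)\|_{H^1}\le A<\infty .
\end{equation}
If $2<p<\frac73$, this holds for every $\psi_0\in H^1$; see \cite[Section 4]{CW1}.

We call $f\in H^1$ a \emph{free localized state} if the solution $u$ of \eqref{SP}
with $\rho\equiv0$ and $u(0)=f$ exists on $\R$, is bounded in $H^1$, and satisfies
\[
\sup_{t\in\R}\ \inf_{y\in\R^3}\int_{\R^3}|x-y|^{\frac1{13}}|u(t,x)|^2\,dx<\infty .
\]
We call $f$ a \emph{trapped localized state} if the same holds for the system with doping $\rho$,
with $y=0$. The orbit of a localized state is relatively compact in $L^2$ up to translations,
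so it loses no mass by radiation in either time direction.
The exponent $\frac1{13}$ is not optimized.

\begin{theorem}[Resolution into localized states]\label{thm1}
Let $2<p<5$, and assume \eqref{rho} and \eqref{bd}. Suppose that either $\rho\equiv0$, or
\begin{equation}\label{over}
\liminf_{t\to\infty}\int_{|x|\le R_0}|\psi(t,x)|^2\,dx>Z\quad\text{for some }R_0>0 .
\end{equation}
Then there exist a set $\K$ of nonzero free localized states and a set $\K_0$ of trapped
localized states, both bounded in $H^1$ and compact in $L^2$, an integer $J\ge0$, and
\[
u_0(t)\in\K_0,\qquad u_i(t)\in\K,\quad x_i(t)\in\R^3\quad(1\le i\le J),
\]
such that
\begin{equation}\label{dec}
\lim_{t\to\infty}\Big\|\psi(t)-u_0(t)-\sum_{i=1}^Ju_i(t)\big(\cdot-x_i(t)\big)\Big\|_{L^q(\R^3)}=0
\quad\text{for all }2<q<6 .
\end{equation}
The limits $v_i=\lim_{t\to\infty}x_i(t)/t$ exist, and $|x_i(t)-x_k(t)|\to\infty$ for $i\ne k$.
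If $\rho\equiv0$, then $\K_0=\{0\}$. Otherwise $|x_i(t)|\to\infty$ for $1\le i\le J$.
\end{theorem}

Condition \eqref{over} is automatic if $Z<0$. It also holds for a solution that stays
close enough to a compact set of standing wave profiles of mass $\mu>Z$.
Without \eqref{over}, we can still describe everything that leaves the doping region.

\begin{theorem}[General doping profile]\label{thm2}
Let $2<p<5$ and $2<q<6$, and assume \eqref{rho} and \eqref{bd}.
There is a set $\K$ as in Theorem \ref{thm1} for which the following holds.
\begin{enumerate}
\item[\rm(i)] As $t\to\infty$, the measures $t^3|\psi(t,t\xi)|^2d\xi$ converge narrowly
to a measure $\nu$ of total mass $\|\psi_0\|_{L^2}^2$.
\item[\rm(ii)] Every sequence $t_m\to\infty$ has a subsequence along which
$\psi(t_m)-f_0-\sum_{i}f_i(\cdot-x_m^i)\to0$ in $L^q$.
Here the sum is finite, $f_0\in H^1$, $f_i\in\K$, $|x^i_m|\to\infty$,
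and $|x_m^i-x_m^k|\to\infty$ for $i\ne k$.
\item[\rm(iii)] There are $J\ge0$, $u_i(t)\in\K$ and mutually diverging $x_i(t)$,
with $x_i(t)/t\to v_i\ne0$, such that
$\psi(t)-\sum_{i=1}^Ju_i(t)(\cdot-x_i(t))\to0$ in $L^q(|x|\ge\delta t)$ for every $\delta>0$.
\end{enumerate}
\end{theorem}

When $2<p<\frac73$, the number of free states can be estimated by the mass threshold
for stable standing waves. Put $\gamma=\frac{e^2}{8\pi}$ and
\[
D(f)=\iint\frac{|f(x)|^2|f(y)|^2}{|x-y|}\,dx\,dy,\qquad
E_\infty(f)=\frac12\int|\nabla f|^2+\frac\gamma4D(f)-\frac1{p+1}\int|f|^{p+1}.
\]
As in \cite{CW1}, let $\mu^*>0$ be the infimum of the masses $\|f\|_{L^2}^2$ with $E_\infty(f)<0$.

\begin{theorem}[Mass of the free states]\label{thm3}
Let $2<p<\frac73$. Every element of $\K$ has mass at least
\[
\mu_\sharp:=\Big(\frac{2^{3(p-1)/2}}{3(p-1)}\Big)^{\frac1{2p-4}}\mu^* .
\]
Hence $J\le\|\psi_0\|_{L^2}^2/\mu_\sharp$.
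If $\|\psi_0\|_{L^2}^2<\mu_\sharp$, then $\{\psi(t)\}_{t\ge0}$ is relatively compact in $L^q$
for $2<q<6$, and $\psi(t)\to0$ in $L^q$ when $\rho\equiv0$.
\end{theorem}

We now describe the method and the main obstacle.
In the virial identity with a convex weight, the Coulomb term has a good sign
and the focusing term has a bad one.
Since $p>2$, the bad term can be controlled wherever the local mass is small.
We therefore need a weight that is affine near every concentration of mass.
However, these concentrations are not known to follow trajectories:
they may appear, merge and dissolve.
We avoid tracking them by maximizing over a family of convex weights with a penalty.
Maximality forces the weight to be affine at the right places,
and a change of maximizer contributes with the good sign.
The use of a regularized maximum of convex functions comes from linear $N$-body scattering,
where it was developed by Graf \cite{G}, Yafaev \cite{Y} and Derezi\'nski \cite{De}.
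In our construction the weight depends on the solution, and the clusters are parts of its density.

We use this functional twice. With a weight of linear growth, it shows that
no weak limit of the solution radiates.
With a slightly superlinear weight, it is accurate enough to detect the Coulomb repulsion
between distant parts of such a limit, and this yields the localization.

\begin{remark}\label{rem}
\rm These results are a weak form of soliton resolution.
We do not prove that localized states are solitary waves,
nor that the remainder in \eqref{dec} is a modified free wave.
Our compactness holds in $H^\sigma$ for $\sigma<1$, whereas that of \cite{T2} holds in $H^1$.
For $1<p<2$ there are standing waves of arbitrarily small mass \cite{CDSS},
so the lower bound on the masses, on which our proof rests, fails.
\end{remark}

Section 2 contains the virial identity and estimates in regions of small mass.
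The functional is constructed in Section 3.
In Section 4 we show that limit solutions do not radiate, and in Section 5 that they are localized.
The theorems are proved in Section 6, and Section 7 lists open problems.

We write $\|\cdot\|_q$ for the $L^q(\R^3)$ norm and $\br x=(1+|x|^2)^{1/2}$.
Unless stated otherwise, constants depend only on $p,e,\rho,A$.

\section{The virial identity and preliminaries}

Fix a radial $\chi\in C_0^\infty(B(0,1))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,\frac12)$. Put
\begin{equation}\label{exp}
\vt=\tfrac13\min\{5-p,\,2p-4\},\qquad\theta=2^{-12}\vt,\qquad
s_0=1+\tfrac\theta4,\qquad\kappa=\tfrac1{12}.
\end{equation}

\subsection{The virial identity}

We write \eqref{SP} in the form
\begin{equation}\label{eq}
iu_t+\Delta u=\big(W+\gamma|x|^{-1}*|u|^2\big)u-|u|^{p-1}u,
\end{equation}
with $W=-\gamma|x|^{-1}*\rho$. By \eqref{rho}, $W$ and $\nabla W$ are bounded,
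$W$ vanishes at infinity, and
\begin{equation}\label{W}
\nabla W(x)=\gamma Z\frac{x}{|x|^3}+O(|x|^{-3})\quad\text{for }|x|\ge1 .
\end{equation}
The function
\begin{equation}\label{boost}
u(t,x)=e^{-i(v\cdot x/2+|v|^2t/4)}\,\psi(t_0+t,\,x_0+vt+x)
\end{equation}
solves \eqref{eq} with the potential $W(x_0+vt+x)$.

For a solution of \eqref{eq}, let $n=|u|^2$, $j=2\operatorname{Im}\bar u\nabla u$,
and $\vel=j/n$ on $\{n>0\}$. Since $n_t+\operatorname{div}j=0$,
\begin{equation}\label{flux}
\Big|\frac d{dt}\int g\,n\,dx\Big|\le2\|\nabla g\|_\infty\|u\|_2\|\nabla u\|_2 .
\end{equation}
Let $D^2a[\,\cdot\,]$ denote the Hessian of $a$ as a quadratic form, and let
$c_p=\frac{2(p-1)}{p+1}$. For $f\ge0$ we define
\begin{gather*}
k_a(x,y)=\frac{(\nabla a(x)-\nabla a(y))\cdot(x-y)}{|x-y|^3},\\
\V[a;f]=\int\Big(4D^2a[\nabla f]-f^2\Delta^2a-c_pf^{p+1}\Delta a\Big)dx
+\gamma\iint k_a(x,y)f(x)^2f(y)^2\,dx\,dy .
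\end{gather*}
If $a$ is convex, then $k_a\ge0$.
We have $4\operatorname{Re}\partial_k\bar u\,\partial_lu=4\partial_k|u|\,\partial_l|u|+n\vel_k\vel_l$.
Thus, for a weight $a(t,x)$ with bounded derivatives, the usual virial identity reads
\begin{equation}\label{vir}
\frac d{dt}\int(a_tn+\nabla a\cdot j)\,dx
=\int n\,D^2_{t,x}a[(1,\vel)]\,dx+\V[a;|u|]-2\int n\nabla a\cdot\nabla W\,dx .
\end{equation}
It holds for $H^1$ solutions by the standard regularization.
For bounded $a$, the left side is $\frac{d^2}{dt^2}\int an$.

\begin{lemma}\label{lem:conv}
Let $F\in C([-T,T])$ satisfy $F''\ge f_1-f_2$ in the sense of distributions,
where $f_1,f_2\ge0$ are integrable. Then
\[
\int_{-T/2}^{T/2}f_1\,dt+\operatorname*{osc}_{[-T/2,T/2]}F'
\lesssim\frac{|F(T)+F(-T)-2F(0)|}{T}+\int_{-T}^Tf_2\,dt .
\]
\end{lemma}

\begin{proof}
Integrate the nonnegative measure $F''+f_2$ against $1-|t|/T$.
\end{proof}

\subsection{Regions of small mass}

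Let $\sigma(f)=\sup_y\int_{B(y,1)}|f|^2$.

\begin{lemma}\label{lem:small}
If $f\ge0$ and $\|f\|_{H^1}\lesssim1$, then
\begin{equation}\label{GN}
\int f^{p+1}\lesssim\sigma(f)^{\vt/2}\big(\|\nabla f\|_2^2+D(f)\big).
\end{equation}
Moreover, for every ball $B$ of radius $r\ge1$,
\begin{equation}\label{GNloc}
\int_Bf^{p+1}\lesssim\sigma(f1_{2B})^{\vt/2}
\Big(\int_{2B}\big(|\nabla f|^2+r^{-2}f^2\big)+D(f1_{2B})\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $S=\|\nabla f\|_2^2+D(f)\lesssim1$. Following Lions \cite{Li}, we have
$\int f^3=\int\nabla f\cdot\nabla(-\Delta)^{-1}f^2\lesssim S$.
Summing $\int f^3\le\|f\|_2\|f\|_4^2$ over unit cubes, we also get $\int f^3\lesssim\sigma(f)^{1/2}$.
By the H\"older and Sobolev inequalities,
\[
\int f^{p+1}\lesssim\Big(\int f^3\Big)^{\frac{5-p}3}S^{p-2}
\lesssim\sigma(f)^{\vt/2}S^{\frac{2p-1}3-\vt}.
\]
The last exponent is at least $1$, which proves \eqref{GN}. A cutoff gives \eqref{GNloc}.
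\end{proof}

\begin{lemma}\label{lem:coer}
There is $\ep>0$ with the following property. Let $r$ be large and
$b_r(x)=\br x^{s_0}\chi(x/r)$. If $f\ge0$, $\|f\|_{H^1}\le A$ and $\int_{B(0,r)}f^2\le4\ep$, then
\[
\V[b_r;f]\ge c\int_{B(0,2)}f^2-Cr^{s_0-2}.
\]
\end{lemma}

\begin{proof}
Write $s=s_0$. We have $D^2\br x^s\ge s(s-1)\br x^{s-2}$ and
\[
-\Delta^2\br x^s=s(2-s)\big\{(s^2-1)\br x^{s-4}+2(4-s)(s-1)\br x^{s-6}+(4-s)(6-s)\br x^{s-8}\big\}.
\]
Outside $B=B(0,r/2)$, the derivatives of $b_r$ of orders two to four are $O(r^{s-2})$.
So, up to $O(r^{s-2})$, the terms of $\V$ other than the focusing one are bounded below
by a positive multiple of
\[
S=\int_B\big(\br x^{s-2}|\nabla f|^2+\br x^{s-4}f^2\big)
+\iint_{B\times B}\max\{\br x,\br y\}^{s-2}\frac{f(x)^2f(y)^2}{|x-y|}.
\]
Apply \eqref{GNloc} to $B(0,2^k)$ for $1\le2^k\le r/4$, multiply by $2^{k(s-2)}$ and sum.
This gives $\int|\Delta b_r|f^{p+1}\lesssim\ep^{\vt/2}S+r^{s-2}$. It remains to take $\ep$ small.
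\end{proof}

This $\ep$ is fixed from now on. For the solution $\psi$ we put
\[
\Omega(t,r)=\Big\{x:\ |x|\ge r,\ \int_{B(x,r)}|\psi(t)|^2\le3\ep\Big\},\qquad
P(t,r)=\int_{\Omega(t,r)}|\psi(t)|^{p+1}.
\]
Note that $P$ is nonincreasing in $r$.
The next lemma uses a localized interaction Morawetz functional; compare \cite{CKSTT}.

\begin{lemma}\label{lem:mean}
For $t_0\ge0$ and $r\ge1$, we have $\int_{t_0}^{t_0+r}P(t,r)\,dt\lesssim r^{1-\vt/8}$.
\end{lemma}

\begin{proof}
It suffices to treat large $r$ and an interval $I$ of length $cr$, with $c$ small.
Let $Y=\bigcup_{t\in I}\Omega(t,r)$. By \eqref{flux},
$\int_{B(x,r/2)}n(t)\le4\ep$ for all $x\in Y$ and $t\in I$.
Choose $0\le\zeta\le1$ with $|\nabla\zeta|\lesssim1/r$, equal to $1$ within distance $r/8$ of $Y$
and supported within distance $r/4$ of $Y$. With $b=b_{r/4}$, set
\[
\mathcal M(t)=\iint\zeta(y)n(y)\,\nabla b(x-y)\cdot j(x)\,dx\,dy=O(r^{s_0-1}).
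\]
On the support of the integrand, $|\nabla W(x)|\lesssim r^{-2}$.
By \eqref{vir} and the continuity equation,
\begin{align*}
\mathcal M'&=\int\zeta(y)n(y)\,\V[b(\cdot-y);|\psi|]\,dy\\
&\quad+\iint\zeta(y)n(x)n(y)\,\vel(x)\cdot D^2b(x-y)\big(\vel(x)-\vel(y)\big)\,dx\,dy+O(r^{s_0-2}).
\end{align*}
Since $|z||D^2b(z)|\lesssim r^{s_0-1}$, replacing $\zeta(y)$ by $\frac12(\zeta(x)+\zeta(y))$
in the second line costs $O(r^{s_0-2})$. By symmetry, that integral then equals
\[
\frac14\iint(\zeta(x)+\zeta(y))\,n(x)n(y)\,D^2b(x-y)[\vel(x)-\vel(y)]\ \ge\ -Cr^{s_0-2}.
\]
Lemma \ref{lem:coer} now gives
\[
\int_I\iint_{|x-y|\le2}\zeta(y)n(x)n(y)\,dx\,dy\,dt\lesssim r^{s_0-1}\le r^{1/2}.
\]
Let $f$ be $|\psi|$ times a Lipschitz cutoff which equals $1$ on $Y$
and is supported within distance $1$ of $Y$.
Then $\int_I\sigma(f)^2dt\lesssim r^{1/2}$, while $P(t,r)\lesssim\sigma(f)^{\vt/2}$ by \eqref{GN}.
We conclude by the H\"older inequality.
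\end{proof}

\section{A virial functional adapted to the solution}

\subsection{Setting}

Let $s\in\{1,s_0\}$. Let $\tau(t)$ be smooth, with $|\tau'|\le1$ and $\tau_*\le\tau\le L/100$,
where $\tau_*$ is a large constant. Put $\zeta(x)=\chi(x/L)$.
For $s=1$ we also allow $L=\infty$, that is, $\zeta\equiv1$.
In this section $u$ solves \eqref{eq} on a time interval, $\||u|\|_{H^1}\le A$, and
\begin{equation}\label{Wass}
|\nabla W(t,x)|\lesssim\br x^{-2}\quad\text{for }|x|\le L .
\end{equation}
Constants denoted by $C'$ may also depend on $\sup_t\|u(t)\|_{H^1}$.

We say that $g\in C_0^\infty(\R^3)$ is \emph{admissible} if it is supported in $\{|x|\le9\}$,
$\nabla g(0)=0$, and $\|g\|_{C^4}$ is below a small fixed constant. Define
\[
\br x_\tau=(\tau^2+|x|^2)^{1/2},\qquad Q=\br x_\tau^s+\tau^sg(x/\tau),\qquad
\lambda(x)=\br x_\tau^{s-2},\qquad h=\tau^{s-2\kappa}.
\]
Then $\frac12D^2_x\br x_\tau^s\le D_x^2Q\le2D_x^2\br x_\tau^s$, and
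\[
|D_x^kQ|\lesssim\br x_\tau^{s-k}\quad(k\le4),\qquad|\partial_\tau Q|\lesssim\tau^{s-1}.
\]
Moreover $Q$ is jointly convex in $(\tau,x)$.
For $s=1$ this holds because $Q=\tau q(x/\tau)$ with $q$ convex,
and for $s=s_0$ because $D^2_{\tau,x}\br x_\tau^s\gtrsim\lambda$.
We call a point $z$ \emph{regular} if $s=s_0$, or if $s=1$ and $|z|\le\tau^{1+\kappa}$.

\begin{lemma}\label{lem:eng}
There are $C_0,c_0>0$, depending only on $s$, with the following property.
Let $l,l'\le Q$ be affine functions of $x$, and let $H\le c_0\tau^\kappa h$.
Suppose that $Q-l\le H$ and $Q-l'\le H$ at a regular point $z$.
Then $Q-l\le C_0H$ on the set $\{Q-l'\le H\}$.
\end{lemma}

\begin{proof}
Let $x=z+d\omega$ belong to this set, where $|\omega|=1$ and $d\ge0$.
Put $\varphi(y)=(Q-l')(z+y\omega)$ and $m=\varphi''(0)$.
On $|y|\le\br z_\tau/2$, $\varphi''$ is comparable to $m$.
This is clear for $s=s_0$. For $s=1$, the second derivative of $\br\cdot_\tau$ along a line at
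distance $d_0$ from the origin is $(\tau^2+d_0^2)\br\cdot_\tau^{-3}$.
Since $z$ is regular, in both cases $m\br z_\tau^2\gtrsim\tau^\kappa h$.

By convexity $0\le\varphi\le H$ on $[0,d]$, so $m\min\{d,\br z_\tau/2\}^2\lesssim H$.
For small $c_0$ this forces $d<\br z_\tau/2$ and $md^2\lesssim H$. Therefore
\[
(Q-l)(x)+(Q-l)(2z-x)-2(Q-l)(z)\lesssim md^2\lesssim H .
\]
The second term is nonnegative, and the lemma follows.
\end{proof}

\subsection{The maximization problem}

Fix integers $K\ge2A^2/\ep+2$ and $N\ge64/(\theta\vt)$.
Then fix $\Lambda$ large in terms of $K$ and $C_0$. The constant $\tau_*$ is chosen last.
Let $X_0,X_1,\dots$ be independent random variables with density proportional to $(1-y^2)_+^{N-1}$.
They only serve to regularize a maximum.

At a given time, a \emph{configuration} consists of the following pieces.
\begin{itemize}
\item One \emph{pinned} piece, indexed by $i=0$: the constant $l_0=Q(0)=\min_x Q$,
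an integer $0\le k_0\le K$, and the height $H_0=\Lambda^{K+k_0}h$.
\item At most $K$ \emph{free} pieces, indexed by $i\ge1$: an affine function $l_i\le Q$,
an integer $2\le k_i\le K$, and the height $H_i=\Lambda^{k_i}h$.
\end{itemize}
Its weight is the convex function
\begin{equation}\label{a}
a(x)=\mathbb E\max\Big\{Q(x),\ \max_i\big(l_i(x)+H_i+hX_i\big)\Big\}.
\end{equation}
We define
\begin{equation}\label{F}
G(t)=\max\Big\{\int(a-Q)\zeta n\,dx-\ep\sum_ik_iH_i\Big\},\qquad
F_g(t)=\int Q\zeta n\,dx+G(t),
\end{equation}
where the maximum is over all configurations.
If $L=\infty$, then $\int Qn$ means a primitive in time of $\int(Q_tn+\nabla Q\cdot j)$.

The maximum is attained. Indeed, if the coefficients of a sequence of affine minorants of $Q$
are unbounded, then a subsequence tends to $-\infty$ locally uniformly,
and that piece can be dropped.
Also $G$ is continuous, because $Q(t)-Q(t')=O(|t-t'|)$ uniformly in $x$, locally in time.
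Finally $0\le G\lesssim h$. With a suitable choice of the primitives, we thus have
\begin{equation}\label{diff}
F_g-F_0=\tau^s\int g(x/\tau)\,n\,dx+O(\tau^{s-2\kappa}).
\end{equation}

\begin{lemma}\label{lem:max}
Let $a$ be the weight of a maximizing configuration.
Let $w(x)$ be the probability that the maximum in \eqref{a} equals $Q(x)$.
Put $r=c\tau^{1-\kappa}$ with $c$ small.
\begin{enumerate}
\item[\rm(i)] $|\nabla(a-Q)|\lesssim\tau^{s-1-\kappa}$,
and $|D^ka|\lesssim\lambda r^{2-k}$ for $k=2,3,4$.
\item[\rm(ii)] At regular points, $D^2a\ge wD^2Q$, $\ \Delta a\lesssim\lambda w^{1-1/N}$
and $|\nabla w|\lesssim r^{-1}w^{1-1/N}$.
\item[\rm(iii)] On $B(0,r)$, $a$ is constant and $w=0$.
\item[\rm(iv)] If $w(x)>0$, then $\int_{B(x,r)}\zeta n\le3\ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $a=Q+h\Phi(z_0,z_1,\dots)$, where $z_i=(l_i+H_i-Q)/h$ and
$\Phi(z)=\mathbb E\max_i(z_i+X_i)_+$. The derivatives of $\Phi$ of orders one to four are bounded.
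The piece $i$ plays no role outside the closed set
\[
S_i=\{Q-l_i\le H_i+h\}.
\]
Put $d(x)=(h/\lambda(x))^{1/2}$, so that $\tau^{1-\kappa}\le d(x)\le\tau^{-\kappa}\br x_\tau$.
On $B(x,d(x))$ we have $Q-l_i\ge0$ and $|D^2Q|\lesssim\lambda(x)$.
Taylor's formula gives
\begin{equation}\label{grad}
|\nabla(Q-l_i)(x)|\lesssim h/d(x)\quad\text{for }x\in S_i .
\end{equation}
Now (i) follows from the chain rule.

(ii) Let $\pi_i(x)$ be the probability that the piece $i$ realizes the maximum in \eqref{a},
and let $\mu_i=\int\pi_i\zeta n$.
Removing a free piece lowers the integral in \eqref{F} by at most $(H_i+h)\mu_i$,
and saves the cost $\ep k_iH_i$.
The same is true for $i=0$ if we reset $k_0$ to $0$. By maximality,
\begin{equation}\label{mui}
\mu_i\ge(1-\Lambda^{-1})\,\ep k_i .
\end{equation}
Since $\sum\mu_i\le A^2$, we get $\sum k_i\le K-2$.
So we are allowed to add a free piece, or to raise any $k_i$ by one.

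We claim that no regular point belongs to two sets $S_i$ and $S_{i'}$.
Otherwise, label them so that $H_{i'}\le H_i$. Then the piece $i'$ is free, and $k_{i'}\ge2$.
Lemma \ref{lem:eng} with $H=2H_i$ gives $Q-l_i\le2C_0H_i$ on $S_i\cup S_{i'}$.
Raise $k_i$ by one. The maximum in \eqref{a} does not decrease anywhere.
Where it was realized by $i$ or $i'$, it increases by at least $(\Lambda-2C_0-3)H_i$.
By \eqref{mui}, the integral increases by at least
\[
(\Lambda-2C_0-3)(1-\Lambda^{-1})\,\ep(k_i+2)H_i .
\]
The cost increases by at most $\Lambda\ep(k_i+1)H_i$, which is smaller when $\Lambda$ is large.
This contradiction proves the claim.

Near a regular point, therefore, at most one piece $i$ matters, and
\[
w=\mathbb P(X_i<-z_i),\qquad
D^2a=wD^2Q+h^{-1}\Big|\frac{dw}{dz_i}\Big|\,\nabla(Q-l_i)\otimes\nabla(Q-l_i).
\]
Our choice of density gives $|dw/dz_i|\lesssim w^{1-1/N}$. With \eqref{grad}, this proves (ii).

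(iii) On $B(0,r)$ we have $Q-l_0\le h$, so $w=0$ and $B(0,r)\subset S_0$.
By the claim, $a=l_0+H_0$ there.

(iv) If $w(x)>0$, then $(l_i+H_i+h-Q)_+<2h$ at $x$ for all $i$.
By \eqref{grad}, these functions are at most $3h$ on $B(x,r)$.
The tangent plane $l$ of $Q$ at $x$ satisfies $l\ge Q-h$ on this ball.
Add the free piece $l$ with $k=2$. By maximality,
$(\Lambda^2-5)h\int_{B(x,r)}\zeta n\le2\ep\Lambda^2h$.
\end{proof}

\subsection{The differential inequality}

\begin{proposition}\label{prop:F}
The function $F_g$ is locally semiconvex.
For almost every $t$, with $a$ the weight of a maximizer at time $t$, we have
\begin{align}
F_g''&\ge\int\zeta\Big(4D^2a[\nabla|u|]-c_p|u|^{p+1}\Delta a-2n\nabla a\cdot\nabla W\Big)dx\notag\\
&\quad+\gamma\iint\min\{\zeta(x),\zeta(y)\}\,k_a(x,y)\,n(x)n(y)\,dx\,dy-C\mathcal E-C'L^{s-2},
\label{main}
\end{align}
where $\mathcal E=\tau^{s-1}|\tau''|+\tau^{s-2-2\kappa}|\tau'|^2+\tau^{s-4+2\kappa}$.
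\end{proposition}

\begin{proof}
Fix $t_0$ and a maximizer at $t_0$. We extend it to nearby times, keeping the integers $k_i$.
For a free piece, the function $\tau\mapsto\inf_x(Q-l_i)$ is finite and convex.
Let $\beta_i=O(\tau^{s-1})$ be a subgradient at $\tau(t_0)$.
Then $l_i+\beta_i(\tau-\tau(t_0))\le Q$, and we use this as the extension of $l_i$.

All entries of the maximum in \eqref{a} are now convex in $(\tau,x)$,
up to bounded multiples of $h=\tau^{s-2\kappa}$. Hence
\[
D^2_{\tau,x}a\ge-C\tau^{s-2-2\kappa}\,d\tau^2,\qquad|\partial_\tau a|\lesssim\tau^{s-1}.
\]
It follows that $D^2_{t,x}a[(1,\vel)]\ge-C\mathcal E$.
The cost $\ep\sum k_iH_i$ has second derivative $O(\mathcal E)$.

Let $\widetilde F$ be the value of \eqref{F} for this configuration.
It is of class $C^2$ and $\widetilde F\le F_g$, with equality at $t_0$.
We compute $\widetilde F''(t_0)$ from \eqref{vir} with the weight $a\zeta$.
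By Lemma \ref{lem:max}(i), $|\Delta^2a|\lesssim\mathcal E$,
and every local term in which a derivative falls on $\zeta$ is bounded by $C'L^{s-2}$.
In the Coulomb term, if $\zeta(x)\le\zeta(y)$, we write
\[
(\zeta\nabla a)(x)-(\zeta\nabla a)(y)
=\zeta(x)\big(\nabla a(x)-\nabla a(y)\big)+\big(\zeta(x)-\zeta(y)\big)\nabla a(y).
\]
The last term is $O(L^{s-2}|x-y|)$, and so is $(a\nabla\zeta)(x)-(a\nabla\zeta)(y)$.
Thus $\widetilde F''(t_0)$ is at least the right side of \eqref{main}.

This right side is locally bounded below.
The continuous function $F_g$ is touched from below in this way at every point,
so it is locally semiconvex.
Wherever it is twice differentiable, $F_g''(t_0)\ge\widetilde F''(t_0)$.
\end{proof}

By semiconvexity, lower bounds for $F_g''$ which hold almost everywhere
also hold in the sense of distributions.
By Lemma \ref{lem:max}(i) and (iii),
\begin{equation}\label{grada}
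|\nabla a(x)|\lesssim\tau^{s-2}|x|\,1_{\{|x|\ge r\}} .
\end{equation}

Now let $s=1$. By \eqref{Wass} and \eqref{grada}, the term with $W$ is $O(\tau^{-2+\kappa})$.
We have $\Delta a\lesssim\tau^{-1-\kappa}$ at non-regular points,
and $\Delta a\lesssim L^{-1}$ for $|x|\ge L/4$.
At the remaining points $\Delta a\lesssim\tau^{-1}$, and $\Delta a=0$ unless $w>0$.
Dropping the nonnegative terms in \eqref{main}, we obtain
\begin{equation}\label{weak}
F_g''\ge-C\Big(|\tau''|+\tau^{-1-\kappa}+\tau^{-1}\int_{\Omega}|u|^{p+1}\Big)-\frac{C'}L,
\end{equation}
where $\Omega=\{x:\ r\le|x|\le L/4,\ \int_{B(x,r)}n\le3\ep\}$.

\section{Asymptotic velocities and absence of radiation}

\subsection{The asymptotic velocity distribution}

\begin{proof}[Proof of Theorem \ref{thm2}{\rm(i)}]
Take $u=\psi$, $s=1$, $L=\infty$ and $\tau=t\ge\tau_*$.
The integral in \eqref{weak} is at most $P(t,ct^{1-\kappa})$.
By Lemma \ref{lem:mean}, applied on dyadic time intervals, the right side of \eqref{weak} is
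integrable on $[\tau_*,\infty)$. Since $F_g=O(t)$, the quotient $F_g(t)/t$ converges.
By \eqref{diff}, $\int g(x/t)n\,dx$ converges for every admissible $g$.

The radius $9$ in the definition of admissibility may be replaced here by any other,
if the bound on $\|g\|_{C^4}$ is adjusted.
We thus get convergence for all $g\in C_0^\infty$ with $\nabla g(0)=0$,
and these functions are dense in $C_0(\R^3)$.
So the measures converge vaguely to some $\nu$.

The continuity equation gives $\frac d{dt}\|\min\{|x|,R\}\psi\|_2\le2A$.
Integrating over $[0,t]$ with $R=R't$, we find
$\limsup_{t\to\infty}\|\min\{|x|/t,R'\}\psi(t)\|_2\le2A$ for each $R'$.
This proves tightness, and also
\begin{equation}\label{mom}
\int|\xi|^2\,d\nu\le4A^2 .
\end{equation}
\end{proof}

\subsection{From large to small scales}

We measure how far the density is from being stationary in a moving frame by
\[
\Theta_\psi(t_0,x_0,v;R)=\sup_{|t|\le R}\ \sup_g
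\Big|\int g\Big(\frac xR\Big)\Big(|\psi(t_0+t,x_0+vt+x)|^2-|\psi(t_0,x_0+x)|^2\Big)dx\Big|.
\]
Here $g$ runs over the functions supported in $\{|x|\le1\}$ with $|g|\le1$ and $|\nabla g|\le1$.

\begin{lemma}\label{lem:desc}
Let $1\le R\le L\le t_0$. Suppose that either $x_0=v=0$, or $|x_0+vt|\ge2L$ for $|t|\le L$.
Then $\Theta=\Theta_\psi(t_0,x_0,v;\cdot)$ satisfies
\[
\Theta(R)\le CR^{-\vt/128}+C_v\big(\Theta(L)+R/L\big)^{1/8},
\]
where only $C_v$ depends on $v$.
\end{lemma}

\begin{proof}
Put $\delta=(\Theta(L)+R/L)^{1/2}$. We may assume that $R$ is large and $\delta$ is small.
Let $u$ be given by \eqref{boost}; then \eqref{Wass} holds in both cases. Take $s=1$ and
\[
T=\delta L,\qquad\eta=R^{-\vt/32},\qquad\tau=(R^2+\eta^2t^2)^{1/2}\quad(|t|\le T).
\]
Note that $R\le\delta T$ and $\int|\tau''|\,dt\le2\eta$.
The integral in \eqref{weak} is at most $P(t_0+t,c\tau^{1-\kappa})$.
The set where $2^kR\le\tau\le2^{k+1}R$ lies in an interval of length $O(2^kR/\eta)$.
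Lemma \ref{lem:mean} thus gives $F_g''\ge-f$, with
\[
\int_{-T}^Tf\,dt\le C\big(\eta+\eta^{-1}R^{-\vt/16}\big)+C_vT/L\le C\eta+C_v\delta .
\]
Since $Q=|x|+O(\tau)$, we also have
\[
|F_g(T)+F_g(-T)-2F_g(0)|\lesssim L\Theta(L)+R+\eta T\lesssim(\eta+\delta)T .
\]
By Lemma \ref{lem:conv}, the oscillation of $F_g'$ on $[-T/2,T/2]$ is at most $C\eta+C_v\delta$.
By \eqref{diff}, the mean slope of $F_g-F_0$ on this interval is $O(\eta+\delta)$.
Hence $|(F_g-F_0)'|\le C\eta+C_v\delta$ there.
For $|t|\le R$ we have $\tau=R(1+O(\eta^2))$, and \eqref{diff} gives
\[
\Big|\int g(x/R)\big(n(t)-n(0)\big)\,dx\Big|\le C\eta+C_v\delta
\]
for every admissible $g$.

For $0<\beta<1$, each test function in the definition of $\Theta$ is uniformly within $O(\beta)$
of $C\beta^{-3}$ times an admissible function:
make it constant near $0$ and mollify at scale $\beta$.
Thus $\Theta(R)\le C\beta+\beta^{-3}(C\eta+C_v\delta)$, and we optimize in $\beta$.
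\end{proof}

\subsection{Limit solutions}

A solution $u\in C(\R,H^1)$ of \eqref{SP}, with doping $\rho$ or $0$, is called
\emph{non-radiating} if $\||u(t)|\|_{H^1}\le A$ and $\|u(t)\|_{H^1}\le2A$ for all $t$, and
\begin{equation}\label{NR}
\Theta_u(t_0,x_0,0;R)\le CR^{-\theta}\quad\text{for all }t_0\in\R,\ x_0\in\R^3,\ R\ge1 .
\end{equation}
Here $C=C(p,e,\rho,A)$ is the constant furnished by the next proof.

\begin{proposition}\label{prop:NR}
Suppose that $t_m\to\infty$ and $\psi(t_m,x_m+\cdot)\rightharpoonup f\ne0$ in $H^1$,
where either $x_m=0$ for all $m$, or $|x_m|\to\infty$.
Then along a subsequence, $x_m/t_m\to v$ with $\nu(\{v\})\ge\|f\|_2^2$.
Moreover $e^{-iv\cdot x/2}f$ is the initial value of a non-radiating solution,
with doping $\rho$ in the first case and $0$ in the second.
\end{proposition}

\begin{proof}
The first assertion follows from Theorem \ref{thm2}(i). By \eqref{mom}, $|v|\|f\|_2\le2A$.

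Consider the functions \eqref{boost} with $(t_0,x_0)=(t_m,x_m)$.
They are bounded in $H^1$, and their time derivatives are bounded in $H^{-1}$.
A subsequence converges to some $u$ in $C_{\rm loc}(\R,L^q_{\rm loc})$ for $2\le q<6$.
Mass at distance larger than $R$ contributes $O(1/R)$ to the Coulomb potential,
so $u$ is a weak $H^1$ solution with the stated doping.
By the uniqueness of such solutions and the local theory \cite[Chapter 4]{Ca},
$u\in C(\R,H^1)$ and its mass is conserved.
The two bounds on the norms follow by weak lower semicontinuity.

Since we may shift $(t_m,x_m)$ by a fixed vector, \eqref{NR} will follow from
\begin{equation}\label{goal}
\limsup_{m\to\infty}\Theta_\psi(t_m,x_m,v;R)\lesssim R^{-\theta}
\quad\text{whenever }t_m\to\infty\text{ and }x_m/t_m\to v .
\end{equation}
For small $\beta>0$, Theorem \ref{thm2}(i) gives
\[
\limsup_{m\to\infty}\Theta_\psi(t_m,x_m,v;\beta t_m)\le2\nu\big(\{0<|\xi-v|\le2\beta\}\big),
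\]
because the atom at $v$ cancels in the difference. The right side tends to $0$ with $\beta$.
If $v\ne0$, then Lemma \ref{lem:desc} with $L=\beta t_m$ proves \eqref{goal}.

Let $v=0$ and $d_m=|x_m|+R=o(t_m)$. The same argument, centered at the origin, gives
\[
\delta_m^2:=d_m^{-\vt/128}+\Theta_\psi(t_m,0,0;2d_m)\lesssim R^{-\vt/128}+o(1).
\]
We may assume that $\delta_m$ is small. Rescaling the test functions, we have
\[
\Theta_\psi(t_m,x_m,0;L)\le2\delta_m^2d_m/L\quad\text{for }L\le d_m .
\]
If $R\ge\delta_m^{3/2}d_m$, we take $L=R$.
Otherwise we take $L=\delta_md_m\le|x_m|/2$ and apply Lemma \ref{lem:desc} again.
In both cases $\Theta_\psi(t_m,x_m,0;R)\lesssim R^{-\vt/128}+\delta_m^{1/16}$.
This proves \eqref{goal}, since $\theta=\vt/(128\cdot32)$.
\end{proof}

\section{Localization of non-radiating solutions}

In this section $s=s_0$, and $u$ is non-radiating.
We first obtain a version of Lemma \ref{lem:mean} which holds at each time.

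\begin{lemma}\label{lem:pt}
Suppose that $r\ge1$ and $\int_{B(x_0,r)}n(t_0)\le3\ep$.
In the doped case suppose also that $|x_0|\ge r$. Then
\[
\int_{B(x_0,1)}n(t_0)\lesssim r^{-\theta/8}.
\]
In particular, a nonzero undoped non-radiating solution has mass larger than $3\ep$.
\end{lemma}

\begin{proof}
We may take $t_0=0$ and $r$ large. Let $T=r^{1-\theta/2}$ and
$I(t)=\int b_{r/2}(x-x_0)n\,dx$.
By \eqref{flux}, the mass in $B(x_0,r/2)$ is at most $4\ep$ for $|t|\le T$.
By \eqref{vir} and Lemma \ref{lem:coer},
\[
I''\ge c\int_{B(x_0,2)}n-Cr^{s-2}.
\]
By \eqref{NR}, $|I(\pm T)-I(0)|\lesssim r^{s-\theta}$. Lemma \ref{lem:conv} gives
\[
\int_{-T/2}^{T/2}\int_{B(x_0,2)}n\,dx\,dt\lesssim r^{s-1-\theta/2}=r^{-\theta/4}.
\]
Since $\int\chi((x-x_0)/2)\,n\,dx$ is Lipschitz in time, the estimate follows.
For the last assertion, let $r\to\infty$.
\end{proof}

\begin{proposition}\label{prop:loc}
{\rm(i)} If $u\ne0$ is undoped, then
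$\sup_t\inf_y\int|x-y|^{1/13}n(t)\,dx\le C$.

{\rm(ii)} Let $u$ have doping $\rho$, and suppose that
$\int_{B(0,R_0)}n(t)\ge Z+c_1$ for all $t$, with $c_1>0$.
Then $\sup_t\int|x|^{1/13}n(t)\,dx\le C$, where $C$ also depends on $R_0$ and $c_1$.
\end{proposition}

\begin{proof}
By time translation it suffices to consider $t=0$. For large $R$, take
\[
\tau=(R^{10/3}+t^2)^{3/10},\qquad|t|\le T=L^{1-\theta/2},
\]
where $L$ will tend to infinity. Then $|\tau'|\lesssim\tau^{-2/3}$ and
$|\tau''|\lesssim\tau^{-7/3}$, so that
\[
\mathcal E\lesssim\tau^{s-10/3},\qquad\int_\R\tau^{s-10/3}\,dt\lesssim R^{s-5/3}.
\]

\emph{Step 1: the focusing term in \eqref{main}.}
By Lemma \ref{lem:max}, the region $|x|\ge L/4$ contributes $O(L^{s-2})$,
and the region $w\le\tau^{-2}$ contributes $O(\tau^{s-10/3})$.
Cover the rest by balls $B$ of radius $r_1=c'r\tau^{-2/N}$,
with centers $x_B$ in that set, such that the balls $2B$ have bounded overlap.

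Since $|\nabla w^{1/N}|\lesssim1/r$, for small $c'$ the functions $w$ and $\lambda$ are comparable
on $2B$ to their values at $x_B$. With $\lambda_B=w(x_B)\lambda(x_B)$, we therefore have
\[
D^2a\gtrsim\lambda_B,\qquad\Delta a\lesssim\tau^{2/N}\lambda_B\qquad\text{on }2B .
\]
By Lemma \ref{lem:max}(iii) and (iv), Lemma \ref{lem:pt} applies at every point of $2B$.
So $\sigma(u1_{2B})\lesssim r^{-\theta/8}$, and \eqref{GNloc} gives
\[
\int_B|u|^{p+1}\Delta a\lesssim\tau^{2/N}r^{-\theta\vt/16}
\Big(\int_{2B}D^2a[\nabla|u|]+\iint_{2B\times2B}k_a\,n(x)n(y)
+\frac{\tau^{s-2}}{r_1^2}\int_{2B}n\Big).
\]
By the choice of $N$, the prefactor tends to $0$ as $\tau\to\infty$,
and $\tau^{s-2}r_1^{-2}\lesssim\tau^{s-10/3}$.
Summing over $B$, we absorb the focusing term into the kinetic and Coulomb terms,
up to $O(\tau^{s-10/3}+L^{s-2})$.
This uses only pairs $(x,y)$ with $|x-y|<\tau$ and $|x|,|y|\ge r$.

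\emph{Step 2: the repulsion.} Put
\[
m_1(t)=\int_{|x|\le2\tau}n,\qquad m_2(t)=\int_{3\tau\le|x|\le9\tau}n .
\]
Let $\Gamma=m_1m_2$ in case (i), and $\Gamma=m_2$ in case (ii). We claim that
\begin{equation}\label{strong}
F_g''\ge c\tau^{s-3}\Gamma-C\tau^{s-10/3}-CL^{s-2}.
\end{equation}
If $|x|,|y|\le9\tau$ and $|x-y|\ge\tau$, then $k_Q(x,y)\gtrsim\tau^{s-3}$.
By Lemma \ref{lem:max}(i), also $k_a(x,y)\gtrsim\tau^{s-3}$.
This proves \eqref{strong} in case (i).

In case (ii) we keep the pairs with one point in $B(0,R_0)$, where $\nabla a=0$.
By \eqref{W} and \eqref{grada}, these pairs and the term with $W$ add up to
\[
2\gamma\Big(\int_{B(0,R_0)}n-Z\Big)\int\zeta n\,\frac{x\cdot\nabla a}{|x|^3}\,dx
+O(\tau^{s-2}r^{-2}).
\]
Here $x\cdot\nabla a/|x|^3=k_a(x,0)\ge0$, and \eqref{strong} follows again.

\emph{Step 3: integration in time.}
We have $Q=|x|^s+O(\tau^s)$. By \eqref{NR} at scale $L$,
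\[
\frac{|F_g(T)+F_g(-T)-2F_g(0)|}T+TL^{s-2}\lesssim L^{-\theta/4}+\frac{\tau(T)^s}T .
\]
The right side tends to $0$ as $L\to\infty$.
By \eqref{diff}, so does the mean slope of $F_g-F_0$ on $[-T/2,T/2]$.
For large $L$, Lemma \ref{lem:conv} thus gives
\begin{equation}\label{two}
\int_{-T/2}^{T/2}\tau^{s-3}\Gamma\,dt\lesssim R^{s-5/3},\qquad
|(F_g-F_0)'|\lesssim R^{s-5/3}\quad\text{on }[-T/2,T/2].
\end{equation}
For $|t|\le R^{3/2}$ we have $\tau=R(1+O(R^{-1/3}))$.
Since $2\kappa=\frac16$, \eqref{diff} and the second bound in \eqref{two} yield
\[
\int g(x/\tau)\,n(t)\,dx=\int g(x/R)\,n(0)\,dx+O(R^{-1/6}).
\]
Taking for $g$ small multiples of two cutoff functions, we obtain for these times
\[
m_1(t)\ge\int_{|x|\le R}n(0)-CR^{-1/6},\qquad
m_2(t)\ge\int_{4R\le|x|\le8R}n(0)-CR^{-1/6}.
\]
By the first bound in \eqref{two}, the mean of $\Gamma$ over $|t|\le R^{3/2}$ is $O(R^{-1/6})$.

\emph{Step 4: conclusion.}
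In case (ii) we get $\int_{4R\le|x|\le8R}n(0)\lesssim R^{-1/6}$, and we sum over dyadic $R$.

In case (i) the origin is arbitrary. So for every $z$, at time $0$,
\[
\alpha_z\beta_z\lesssim R^{-1/6},\qquad\text{where }\ 
\alpha_z=\int_{|x-z|\le R}n,\quad\beta_z=\int_{4R\le|x-z|\le8R}n .
\]
Summing over $z\in R\mathbb Z^3$ and using the Cauchy-Schwarz inequality, we find
\[
\iint_{5R\le|x-y|\le7R}n(x)n(y)\le\sum_z\alpha_z\beta_z
\lesssim R^{-1/12}\sum_z(\alpha_z\beta_z)^{1/2}\lesssim R^{-1/12}.
\]
Hence $\iint|x-y|^{1/13}n(x)n(y)\lesssim1$.
Since $\int n>3\ep$ by Lemma \ref{lem:pt}, this proves (i).
\end{proof}

\section{Proof of the main theorems}

Consider the nonzero weak limits $f$ of sequences $\psi(t_m,x_m+\cdot)$
with $t_m\to\infty$ and $|x_m|\to\infty$. If $\rho\equiv0$, we allow arbitrary $x_m$.
By Propositions \ref{prop:NR} and \ref{prop:loc} and Galilean invariance,
each such $f$ is a free localized state, and Lemma \ref{lem:pt} gives $\|f\|_2^2\ge3\ep$.
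A translate of $f$ satisfies $\int|x|^{1/13}|f|^2\le C_1$, with a uniform constant $C_1$.
Let $\K$ be the set of those limits which satisfy this bound.
It is bounded in $H^1$ and relatively compact in $L^2$. It is closed by a diagonal argument.

If $\rho\not\equiv0$ and \eqref{over} holds, let $\K_0$ be the set of weak limit points of $\psi(t)$
as $t\to\infty$. By Propositions \ref{prop:NR} and \ref{prop:loc}(ii),
it consists of trapped localized states and is compact in $L^2$.
If $\rho\equiv0$, put $\K_0=\{0\}$.

\begin{proof}[Proof of Theorem \ref{thm2}{\rm(ii)}]
We use the profile decomposition in $H^1$ \cite{HK}.
Along a subsequence, there are mutually diverging sequences $x_m^i$
and weak limits $f_i$ of $\psi(t_m,x^i_m+\cdot)$ such that
\[
\sum_i\|f_i\|_2^2\le\|\psi_0\|_2^2,\qquad
\lim_{k\to\infty}\limsup_{m\to\infty}\Big\|\psi(t_m)-\sum_{i\le k}f_i(\cdot-x_m^i)\Big\|_q=0 .
\]
After a further extraction, at most one of these sequences is bounded,
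and we may take it to be $x^0_m=0$.
Each of the other nonzero profiles belongs to $\K$ after a translation.
Their number is therefore at most $A^2/(3\ep)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
In the decomposition above, $f_0\in\K_0$ if $\rho\not\equiv0$.
If $\rho\equiv0$, then $f_0$ is zero or a translate of an element of $\K$,
and in the latter case we count it among the free states.
Since the sequence $t_m$ was arbitrary, we can choose for all large $t$ a decomposition
as in \eqref{dec}, with a bounded number $J(t)$ of free states and an error tending to $0$ in $L^3$.
The centers diverge from each other, and also from $0$ if $\rho\not\equiv0$.
Interpolation gives convergence for all $2<q<6$.

We show that $J(t)$ is eventually constant. Choose $R_1$ so large that the following holds.
Each element of $\K$ has mass at most $\ep/2$ outside $B(0,R_1/2)$.
By \eqref{flux}, $\int\chi((x-y)/R_1)|\psi|^2dx$ changes by at most $\ep/2$ in unit time,
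for every $y$.

Let $|t-t'|\le1$, and let $y$ be a center at time $t$.
Then $\psi(t')$ has mass at least $2\ep-o(1)$ in $B(y,R_1)$.
If no center at time $t'$ were within $2R_1$ of $y$,
this mass would be at most $\ep/2+o(1)$, by the separation of the centers.
Exchanging $t$ and $t'$, we obtain a bijection between the two sets of centers.
So $J(t)$ is constant for large $t$, and the centers can be labeled so that
$|x_i(t)-x_i(t')|\le2R_1$ for $|t-t'|\le1$.

By Proposition \ref{prop:NR}, $x_i(t)/t$ approaches the finite set
$V=\{v:\nu(\{v\})\ge3\ep\}$. Its increments over unit time tend to $0$, so it converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}{\rm(iii)}]
Choose $\delta_0>0$ such that $|v|>2\delta_0$ for all $v\in V\setminus\{0\}$.
In (ii), each center satisfies either $x_m^i=o(t_m)$ or $|x_m^i|>2\delta_0t_m$ for large $m$,
along a subsequence.
The profiles of the first kind, and $f_0$, tend to $0$ in $L^q(|x|\ge\delta t_m)$
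for every $\delta>0$.
We apply the preceding proof to the centers of the second kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
An element of $\K$ of mass $\mu$ gives, after a Galilean transformation,
a non-radiating solution $u$ which is localized around points $y(t)$.
We may assume $y(0)=0$.
By \eqref{NR} with $g=(1-|x|)_+$, we have $\sup_{|t|\le T}|y(t)|=o(T)$.
Apply \eqref{vir} on $[0,T]$ with $a=R^2\br{x/R}$ and $R=\delta T$.
This gives a time $t_T\in[0,T]$ with $\V[a;|u(t_T)|]\le C\delta$.

The functions $|u(t_T,y(t_T)+\cdot)|$ are bounded in $H^1$ and relatively compact in $L^2$.
The Hessians $D^2a(y(t_T)+\cdot)$ are nonnegative, bounded,
and tend to the identity locally uniformly.
Letting $T\to\infty$ and then $\delta\to0$, we find by lower semicontinuity
a function $f\ge0$ of mass $\mu$ such that
\begin{equation}\label{last}
\|\nabla f\|_2^2+\frac\gamma4D(f)\le\frac{3(p-1)}{2(p+1)}\int f^{p+1}.
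\end{equation}
For $b=2\mu^*/\mu$, the function $2^{-1/2}b^2f(bx)$ has mass $\mu^*$, so its energy is nonnegative.
This means that
\[
\|\nabla f\|_2^2+\frac\gamma4D(f)\ge
2^{\frac{3p-5}2}\Big(\frac{\mu^*}\mu\Big)^{2p-4}\frac1{p+1}\int f^{p+1}.
\]
Comparison with \eqref{last} gives $\mu\ge\mu_\sharp$.
The other assertions follow from Theorem \ref{thm1} and Theorem \ref{thm2}(ii).
\end{proof}

\section{Concluding remark and open problems}

The Coulomb repulsion entered the proof in two ways.
It prevents small masses from binding, and this limits the number of free states.
It also pushes distant parts of a solution apart,
and this rules out slowly spreading non-radiating solutions.
Under the assumptions of Theorem \ref{thm1}, two main questions remain
on the way to full soliton resolution.

\medskip\noindent
\textbf{Problem 1.} Is every localized state a standing wave, up to the symmetries of the system?

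\smallskip\noindent
\textbf{Problem 2.} Is the remainder in \eqref{dec} asymptotic in $L^2$ to a modified free wave?

\medskip
When \eqref{over} fails, the net force of the doping region may be attractive at large distances,
and Step 2 in the proof of Proposition \ref{prop:loc} breaks down.
We do not know whether the profile $f_0$ in Theorem \ref{thm2}(ii) is then a localized state.

\end{document}
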